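\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Kb}{\overline{K}_1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
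\newcommand{\inv}{\operatorname{inv}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{\mathrm{HS}}

\title{Aperiodic automorphisms of\\ reduced free group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aperiodic automorphisms of the reduced $C^*$-algebra of a free group $\F_n$,
$2\le n\le\infty$, are classified up to outer conjugacy by their extensions to
the free group factor and their actions on algebraic $K_1$. The classes
correspond bijectively to the conjugacy classes of the group
$\Out(L(\F_n))\times(\T^n\rtimes GL_n(\Z))$.
\end{abstract}

\section{Introduction}

Evans and Kishimoto \cite{EK} showed that two automorphisms of an AF algebra
which have the Rohlin property and agree on $K_0$ are outer conjugate. From this
they obtained a $C^*$-version of Connes' theorem \cite{C2} on trace scaling
automorphisms. Agreement on $K_0$ means approximate unitary equivalence, so
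their theorem raises a general question: when can this weak relation be improved
to outer conjugacy? Their intertwining argument has been used to answer it for
Kirchberg algebras \cite{Nak}, for a class of simple AH algebras \cite{Mat} and
for the Jiang--Su algebra \cite{Sat}, and the theory now reaches actions of
amenable groups \cite{IM,GS,X}. In all of these results the algebra is nuclear
and rich in central sequences. Here we answer the question for the reduced
$C^*$-algebras of free groups, which have neither property.

Let $2\le n\le\infty$, $A=C^*_r(\F_n)$ and $M=L(\F_n)$. An automorphism $\alpha$
of $A$ is {\em aperiodic} if all its non-zero powers are outer. Two
automorphisms are {\em outer conjugate} if
$\alpha=\Ad U\circ\sigma\circ\beta\circ\sigma^{-1}$ for some automorphism
$\sigma$ and some unitary $U$ of $A$. Every $\alpha$ extends to an automorphism
$\bar\alpha$ of $M$. It also acts on the Hausdorffized algebraic $K_1$-group
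$\Kb(A)\cong\T\times\Z^n$, by an automorphism $\kappa(\alpha)$ fixing $\T$. We
thus have an invariant
$$
\inv(\alpha)=([\bar\alpha],\kappa(\alpha))\ \in\ \Out(M)\times(\T^n\rtimes GL_n(\Z)).
$$
We shall prove that {\em two aperiodic automorphisms are outer conjugate if and
only if their invariants are conjugate, and that every value of the invariant is
taken by an aperiodic automorphism} (Theorem \ref{main}). The central point is
that approximately unitarily equivalent aperiodic automorphisms are outer
conjugate (Theorem \ref{equal}). No outerness is required of $\bar\alpha$. For
example, the approximately inner aperiodic automorphisms form a single class.

The Rohlin property is of no use here. Since $M$ is full, central sequences of
$A$ are asymptotically scalar in trace, and there are no Rohlin towers, not even
towers of positive elements. What remains is the ideal $J$ of sequences which
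tend to zero in trace. In Section 2 we show that $A$ looks nuclear from a corner
of small trace. This rests on the strong convergence of random unitaries with
large matrix coefficients \cite{BC,CGH}, whose relevance to free group factors
was discovered by Hayes \cite{Hay}. In Section 3 we deduce that $J$ contains
copies of all weakly nuclear representations of $A$, and that these copies can
be made orthogonal to their translates under an aperiodic automorphism. This
absorption property takes the place of the Rohlin property. In Section 4 it
yields the stability, or 1-cohomology, property. In Section 5 we determine the
kernel and the range of the invariant, which is the part played by Elliott's
theorem in the AF case. Section 6 contains the intertwining argument, which is
that of \cite{EK}.

The use of $J$ together with the stable uniqueness theorem of Dadarlat and Eilers
\cite{DE} comes from Schafhauser \cite{Sch} and from \cite{CGSTW}. It was applied
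to $C^*_r(\F_n)$ in \cite{KES}. The proof of absorption follows the excision
technique of Matui and Sato \cite{MS}, and its equivariant part is modelled on
the isometric shift absorption of Gabe and Szab\'o \cite{GS}. The two
constructions on the Cayley tree go back to \cite{PV,JV}. Isomorphism theorems
for non-nuclear reduced free products have recently been found in
\cite{HP,Sh,ELN}. The uniqueness theorem for maps in \cite{ELN} needs a nuclear
domain, and it is shown there that $K$-theory and traces do not determine
automorphisms of such products up to approximate unitary equivalence. We know of
no earlier classification up to outer conjugacy on algebras of this kind.

\section{Small corners}

Let $\Gamma=\F_n$ have free generators $g_i$. We write $\lambda_g$ for the
canonical unitaries, $\lambda_i=\lambda_{g_i}$, and $\tau$ for the canonical
trace. We use the following facts. The algebra $A$ is simple with unique trace
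\cite{P}, exact \cite{BO}, of stable rank one \cite{DHR}, and has strict
comparison \cite{AGKP,Rob}. We have $K_0(A)=\Z[1]$, the group $K_1(A)$ is free
on the classes $[\lambda_i]$ \cite{PV}, and $A$ is $KK$-equivalent to a
commutative algebra \cite{Cu,Tu}. The factor $M$ is full, i.e., its inner
automorphisms form a closed subgroup \cite{C1}.

Put $\Lambda=\Gamma*\F_\infty$ and $N=L(\Lambda)\supset M$. Fix a finite set
$S\subset\Lambda$. For a family $b=(b_g)_{g\in S}$ in a $C^*$-algebra $Q$, let
$\|b\|_S$ be the norm of $\sum_g\lambda_g\otimes b_g$ in
$C^*_r(\Lambda)\otimes_{\min}Q^{\rm op}$. Note that $\|b_g\|\le\|b\|_S$.

\begin{lem}\label{flat}
For any $\eps>0$ there is a $\delta>0$ with the following property. If $f\in N$
is a projection with $\tau(f)\le\delta$, $b$ is a family in $fNf$ with
$\|b\|_S\le1$, and $y,z\in Nf$, then
$$
\Big|\sum_g\tau(z^*\lambda_gyb_g)\Big|\le\|y\|_2\|z\|_2+\eps\,\tau(f)\|y\|\|z\|.
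$$
\end{lem}

\begin{proof}
Let $\eps<1$. Assign independent Haar distributed $d\times d$ unitaries to the
free generators of $\Lambda$, and let $U_g$ be the word corresponding to $g$. For
$1\le k\le d$ and a family $b$ in $M_k$ with $\|b\|_S\le1$ put
$$
F_b=\frac1k\sup_{Y,Z}\Big(\Big|\sum_g\Tr(Z^*U_gYb_g)\Big|-\|Y\|_{\HS}\|Z\|_{\HS}\Big),
$$
where $Y,Z$ run over the $d\times k$ contractions. Then $0\le F_b\le|S|$ and
$F_b\le\max\{0,\|\sum_gU_g\otimes b_g^T\|-1\}$. By \cite[Theorem 1.5]{CGH} (see
also \cite{BC}), for each $\eta>0$ the probability that
$\|\sum_gU_g\otimes b_g^T\|>1+\eta$ tends to zero as $d\to\infty$, uniformly in
$k\le d$ and in $b$. Hence $\mathbb EF_b\le\eps$ for all such $k$ and $b$ once
$d$ is large.

Let $L=1+\sum_{g\in S}|g|$, where $|g|$ is the word length. Since
$\|Yb_gZ^*\|_{\HS}\le\sqrt k$, the function $F_b$ is $L/\sqrt k$-Lipschitz for
the $\ell^2$-sum of the Hilbert--Schmidt metrics on the generators. By
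concentration of measure \cite[Corollary 17]{MM}, for large $d$,
$$
\mathbb P(F_b>2\eps)\le\exp(-dk\eps^2/12L^2).
$$
The unit ball of $\|\cdot\|_S$ has an $\eps$-net with at most
$(3/\eps)^{2|S|k^2}$ points, and $|F_b-F_{b'}|\le|S|\,\|b-b'\|_S$. Choose
$\delta<1/2$ with $4|S|\delta\log(3/\eps)\le\eps^2/24L^2$. For $k\le2\delta d$ we
get
$$
\mathbb P\big(\sup\nolimits_bF_b>(|S|+2)\eps\big)\le\exp(-dk\eps^2/24L^2).
$$
This is summable over $k$ and $d$. So almost surely, for all large $d$, we have
$F_b\le(|S|+2)\eps$ for all $k\le2\delta d$ and all $b$. Also the normalized trace
of $U_g$ tends almost surely to $\tau(\lambda_g)$ for all $g$. Fix a sample with
both properties. It embeds $N$ in a tracial ultraproduct of the algebras $M_d$.

Let $f\ne0$, $b,y,z$ be as in the statement, with $\|y\|,\|z\|\le1$. Represent $f$
by projections $f_d$ of rank at most $2\delta d$, and $y,z$ by contractions in
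$M_df_d$. Since $C^*_r(\Lambda)$ is exact, $b$ lifts to a family in
$\prod_df_dM_df_d$ with $\|\cdot\|_S\le1+\eps$. Passing to the limit in the bound
on $F_b$, we obtain
$$
\Big|\sum_g\tau(z^*\lambda_gyb_g)\Big|\le(1+\eps)\big(\|y\|_2\|z\|_2+(|S|+2)\eps\,\tau(f)\big).
$$
As $\|y\|_2\|z\|_2\le\tau(f)$, this is the assertion with $\eps$ replaced by a
fixed multiple of it.
\end{proof}

\begin{lem}\label{norm}
Lemma \ref{flat} remains true with the bound $(1+\eps)\|y\|_2\|z\|_2$.
\end{lem}

\begin{proof}
Let $\|y\|_2=\|z\|_2=1$ and $h=y^*y+z^*z$, and put $t_j=2^{-j}\tau(f)$. In a
maximal abelian subalgebra of $fNf$ containing $h$ we can write
$f=\sum_{j\ge0}f_j$, with projections $f_j$ of trace $t_j/2$, in such a way that
$hf_{j+1}\ge\mu_jf_{j+1}$, where $\mu_j=\|hf_j\|$. The numbers
$\nu_j=(\mu_jt_j)^{1/2}$ then satisfy $\sum_j\nu_j^2\le4\tau(h)=8$. The sum to be
estimated is $\sum_{j,l}c_{jl}$, where
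$$
c_{jl}=\sum_g\tau(f_lz^*\lambda_gyf_jb_g),\qquad
|c_{jl}|\le|S|(\mu_j\mu_l)^{1/2}\min\{t_j,t_l\}=|S|\,\nu_j\nu_l\,2^{-|j-l|/2}.
$$

Fix $m\in\N$. There are $m$ ways of cutting $\{0,1,2,\dots\}$ into intervals of
length $m$, the first one being allowed to be shorter. At most $|j-l|$ of them
separate $j$ from $l$. So for one of them the sum of $|c_{jl}|$ over the
separated pairs is at most
$$
\frac{|S|}m\sum_{j,l}\nu_j\nu_l\,|j-l|\,2^{-|j-l|/2}\le\frac{C|S|}m,
$$
with an absolute constant $C$. Let $I$ be one of the intervals, $i$ its last
element, and $f_I=\sum_{j\in I}f_j$. Then $\tau(f_I)\le2^mt_i$ and
$\|yf_I\|^2,\|zf_I\|^2\le\mu_i$. If $\delta$ is given by Lemma \ref{flat} for
$\eps'$, that lemma applied to $(f_Ib_gf_I)$ gives
$$
\Big|\sum_{j,l\in I}c_{jl}\Big|\le\|yf_I\|_2\|zf_I\|_2+\eps'2^m\nu_i^2.
$$
Thus $|\sum c_{jl}|\le1+8\cdot2^m\eps'+C|S|/m$. Choose $m$ first and then $\eps'$.
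\end{proof}

\begin{prop}\label{corner}
For any finite $S\subset\Lambda$ and $\eps>0$ there is a $\delta>0$ such that for
every non-zero projection $p\in N$ with $\tau(p)\le\delta$ there is a unital
completely positive (u.c.p.) map $\Psi:B(\ell^2\Lambda)\to pNp$ with
$\|\Psi(\lambda_g)-p\lambda_gp\|\le\eps$ for $g\in S$.
\end{prop}

\begin{proof}
We may assume that $e\in S=S^{-1}$. Let $Q\cong N^{\rm op}$ be the algebra of
right multiplications on $pL^2(N)$, so that $Q'=pNp$. On the operator system
$\mathcal S=\sum_{g\in S}\lambda_g\otimes Q\subset B(\ell^2\Lambda)\otimes_{\min}Q$
define $T(\lambda_g\otimes b)=p\lambda_gp\cdot b$.

We claim that $\|T\|_{\rm cb}\le1+\eps$ if $2\tau(p)$ is less than both $1$ and
the $\delta$ of Lemma \ref{norm}. An element of $M_m(\mathcal S)$ is given by a
family $b$ in $M_m(N)$, acting from the right on rows in $pM_{1,m}(N)$. The join
of the right supports of two such rows $y,z$ has unnormalized trace at most
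$2\tau(p)$. So it equals $w^*w$ for a partial isometry $w\in M_{1,m}(N)$. The
claim follows from Lemma \ref{norm} applied to $ww^*$, $yw^*$, $zw^*$ and
$(wb_gw^*)$.

Let $X=\sum_g\lambda_g\otimes b_g\in M_m(\mathcal S)$ be positive. If $b_e=1$,
then $\|b_g\|\le1$ for all $g$, so $0\le X\le|S|$. Applying the claim to $|S|-X$
gives $T(X)\ge-\eps|S|$. Since $T$ is a $Q$-bimodule map, conjugation by
$(b_e+\eta)^{-1/2}$ with $\eta\to0$ shows that $T(X)\ge-\eps|S|b_e$ in general.
Hence
$$
T'(X)=(1+\eps|S|)^{-1}(T(X)+\eps|S|b_e)
$$
is u.c.p. By Arveson's theorem it extends to a u.c.p.\ map from
$B(\ell^2\Lambda)\otimes_{\min}Q$ to $B(pL^2(N))$. It is the identity on $Q$, so
$Q$ lies in its multiplicative domain and $\Psi=T'(\cdot\otimes1)$ takes values
in $Q'=pNp$. Finally $\|\Psi(\lambda_g)-p\lambda_gp\|\le\eps|S|$.
\end{proof}

We shall pass from $M$ back to $A$ by Haagerup's multipliers \cite{H}, written in
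terms of the free deformation of \cite{IPP}. Given $k$, put $r_i=1-1/k$ for
$i\le k$ and $r_i=0$ for $i>k$. Let $w_i$ be a unitary of trace $r_i$ in the von
Neumann algebra of the $i$th generator of the second free factor of $\Lambda$.
Let $\vartheta_k$ be the automorphism of $N$ which sends $\lambda_i$ to
$\lambda_iw_i$ and fixes the second factor. With $E_M:N\to M$ the trace
preserving expectation, put
$$
m_k=E_M\circ\vartheta_k|_M.
$$
By freeness, $m_k$ multiplies $\lambda_g$ by the product of the numbers $r_i$
over the letters of $g$. Haagerup's inequality says that
$\|x\|\le(l+1)\|x\|_2$ if $x$ is supported on words of length $l$, and so
$m_k(M)\subset A$. The maps $m_k$ are u.c.p. They tend to the identity pointwise,
in norm on $A$ and in $\|\cdot\|_2$ on $M$.

\section{Absorption}

Let $A_\infty=\ell^\infty(\N,A)/c_0(\N,A)$, which contains $A$ as the constant
sequences. Let $J\subset A_\infty$ be the ideal of sequences with
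$\|x_k\|_2\to0$, and let $q:A_\infty\to M^\infty=A_\infty/J$ be the quotient map.
By Kaplansky's density theorem $M^\infty$ is also the quotient of
$\ell^\infty(\N,M)$ by its $\|\cdot\|_2$-null sequences, and so it contains $M$.
Automorphisms of $A$ act on these algebras termwise. A strictly increasing map
$r:\N\to\N$ gives an endomorphism $r^*:(x_k)\mapsto(x_{r(k)})$ of $A_\infty$,
which we call a {\em reindexing}. It fixes $A$ and maps $J$ onto $J$.

We use two standard devices (cf.\ \cite[Sections 3 and 4]{KR}). The first is the
{\em diagonal argument}. Consider countably many norm inequalities for
$*$-polynomials, with coefficients in $A_\infty$, in bounded unknowns from $J$
and their images under the powers of an automorphism. If every finite subsystem
has arbitrarily good approximate solutions, the whole system has a solution. The
second is the existence of {\em central units}. For a separable subalgebra
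$B\subset A_\infty$ there is a positive contraction $x\in J\cap B'$ which acts as
a unit on $B\cap J$. Given $\alpha\in\Aut(A)$ we may also require $\alpha(x)=x$.
For this, make $B$ invariant, average $x$ over many powers of $\alpha$, and use
the diagonal argument.

\begin{df}
Let $B$ be $A$ or $A\otimes C(\T)$, and let $H$ be a Hilbert module. A u.c.p.\
map $\Theta:B\to\LL(H)$ is {\em weakly nuclear} if
$T^*\Theta(\cdot)T:B\to\K(H)$ is nuclear for all $T\in\K(H)$. A u.c.p.\ map
$\varphi:B\to A_\infty$ is {\em $J$-nuclear} if $x^*\varphi(\cdot)x:B\to J$ is
nuclear for all $x\in J$.
\end{df}

These conditions say that the maps into $\K(H)^{**}$ and $J^{**}$ are weakly
nuclear in the von Neumann algebra sense. Recall that a u.c.p.\ map from $B$ to a
von Neumann algebra $\mathcal N$ is weakly nuclear if and only if its product with
the inclusion of $\mathcal N'$ is continuous on $B\otimes_{\min}\mathcal N'$
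\cite[Theorem 3.8.5]{BO}. In particular, if $\varphi:A\to A_\infty$ is a
$J$-nuclear homomorphism and $z$ is a unitary commuting with its range, then the
resulting homomorphism $\varphi\times z$ of $A\otimes C(\T)$ is $J$-nuclear.
Unitary conjugates and reindexings of $J$-nuclear maps are $J$-nuclear.

Given finitely many $J$-nuclear maps, call a separable subalgebra $D\subset J$
{\em admissible} if it is stable under multiplication by their ranges and the
maps are weakly nuclear on the Hilbert module $D$. Every separable subset of $J$
lies in an admissible $D$, which can be taken invariant under a given
automorphism. Indeed, one repeatedly adjoins the countably many products,
translates and ranges of approximate factorizations that are required.

\begin{lem}\label{nuc}
Every unital endomorphism of $A$ is $J$-nuclear as a map into $A_\infty$. For
$\theta\in\Aut(M)$ the u.c.p.\ map $\ell=(m_k\circ\theta)_k:A\to A_\infty$ is
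$J$-nuclear, and $q\circ\ell=\theta|_A$.
\end{lem}

\begin{proof}
For the first assertion it suffices to treat the identity. Since $\theta$ extends
to $N$ as $\theta*\id$, in both cases the map is given by a sequence
$\ell_k=E_M\circ\vartheta_k'|_A:A\to A$ with $\vartheta'_k\in\Aut(N)$.

Let $x=(x_k)\in J$. There are non-zero projections $p_k\in M$ with
$\tau(p_k)\to0$ and $\|x_k-p_kx_k\|\to0$. Apply Proposition \ref{corner} to
$\vartheta_k'^{-1}(p_k)$, with slowly growing $S$ and slowly decreasing $\eps$.
We obtain u.c.p.\ maps $\Psi_k:B(\ell^2\Lambda)\to p_kNp_k$ with
$\|\Psi_k(a)-p_k\vartheta_k'(a)p_k\|\to0$ for $a\in A$. If $l(k)$ grows fast
enough, the completely positive maps
$m_{l(k)}(E_M(x_k^*\Psi_k(\cdot)x_k))$ define a map $B(\ell^2\Lambda)\to J$ which
extends $x^*\ell(\cdot)x$. The inclusion $A\subset B(\ell^2\Lambda)$ is nuclear
because $A$ is exact.
\end{proof}

\begin{lem}\label{K0}
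$K_0(J)=0$.
\end{lem}

\begin{proof}
Unitary matrices over $M^\infty$ lift to sequences of unitary matrices over $M$,
so they are exponentials. Hence $K_1(M^\infty)=0$ and $K_0(J)$ embeds in
$K_0(A_\infty)$. An element of $K_0(J)$ has the form $[p]-[1_d]$ with
$p-1_d\in M_r(J)$. Represent $p$ by projections $p_k\in M_r(A)$. Their traces are
integers tending to $d$, so by cancellation $p_k$ is equivalent to $1_d$ for large
$k$. Thus $[p]=[1_d]$ in $K_0(A_\infty)$.
\end{proof}

The next theorem is our substitute for the Rohlin property.

\begin{theo}\label{absorb}
Let $\varphi:A\to A_\infty$ be a u.c.p.\ map such that $q\circ\varphi$ is
multiplicative. Let $D\subset J$ be a separable subalgebra, $H$ a countably
generated Hilbert $D$-module, and $\Theta:A\to\LL(H)$ a unital weakly nuclear
representation. Then there is a $D$-module map $V:H\to J$ such that
$$
V(\xi)^*V(\eta)=\langle\xi,\eta\rangle,\qquad
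\varphi(a)V(\xi)=V(\Theta(a)\xi),\qquad dV(\xi)=0
$$
for $\xi,\eta\in H$, $a\in A$ and $d\in D$. If $\varphi$ is the inclusion of $A$
and $\alpha$ is an aperiodic automorphism, we can also arrange that
$V(\xi)^*\alpha^k(V(\eta))=0$ for all $k\ne0$.
\end{theo}

\begin{proof}
Let $D_1\subset J$ be generated by $D$ and the elements
$\varphi(aa')-\varphi(a)\varphi(a')$, and let $(\xi_j)$ be dense in $H$. It
suffices to find $y_j\in J$ with
\begin{equation}\label{system}
y_i^*\varphi(a)y_j=\langle\xi_i,\Theta(a)\xi_j\rangle,\qquad D_1y_j=0,\qquad
y_i^*\alpha^k(y_j)=0\quad(k\ne0),
\end{equation}
the last condition being omitted in the first case. For then $V(\xi_j)=y_j$
extends to a map preserving inner products, and
$V(\xi)^*\varphi(a)^*\varphi(a)V(\xi)=V(\xi)^*\varphi(a^*a)V(\xi)$. Expanding
$T^*T$ for $T=\varphi(a)V(\xi)-V(\Theta(a)\xi)$ and for $T=V(\xi)d-V(\xi d)$
gives zero.

By the diagonal argument we need only solve \eqref{system} approximately, for
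$i,j\le m$, for $a$ in a finite set $F\ni1$, and for $0<|k|\le m$. The map
$a\mapsto[\langle\xi_i,\Theta(a)\xi_j\rangle]\in M_m(D)$ is nuclear. So it is
approximated on $F$ by a map $c^*\sigma(\cdot)c$, where $\sigma:A\to M_R$ is
u.c.p.\ and $c\in M_{R,m}(D)$. Fix $c$ and $\sigma$. From now on $\approx$ denotes
an error as small as we please.

An irreducible representation of $A$ contains no non-zero compact operator. By
Glimm's lemma \cite[Section 1.7]{BO} and Kadison's transitivity theorem there are
a pure state $\omega$ and $d_1,\dots,d_R\in A$ with
$\sigma(a)_{pp'}\approx\omega(d_p^*ad_{p'})$ for $a\in F$. By excision \cite{AAP}
there is a non-zero hereditary subalgebra of $A$ all of whose positive
contractions $t$ satisfy
$$
td_p^*ad_{p'}t\approx\omega(d_p^*ad_{p'})t^2\qquad(a\in F).
$$
In the second case, repeated use of Kishimoto's lemma \cite[Lemma 1.1]{K} lets us
shrink this subalgebra so that also $td_p^*\alpha^k(d_{p'}t)\approx0$ for
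$0<|k|\le m$. Choose positive elements $t,f$ of norm one in it with $tf=f$.

Let $x\in J$ be a positive contraction which commutes with $\varphi(A)$ and is a
unit for $D_1$, and put $h=(1-x)\varphi(f)$. Then $h\ge0$, $\varphi(t)h=h$ and
$D_1\varphi(A)h=0$. Represent $h$ and $x$ by positive contractions $h_k$ and $x_k$.
We have $\tau(x_k)\to0$, while $\tau(h_k)\to\tau(f)>0$ by uniqueness of the trace.
So strict comparison gives $(x_k-\frac14)_+\precsim(h_k-\frac12\tau(f))_+$ for
large $k$. Hence there is an $s\in J\cap\overline{hA_\infty}$ with
$s^*s=2(x-\frac12)_+$. Note that $s^*s$ is a unit for $D$, that $\varphi(t)s=s$,
and that $D_1\varphi(A)s=0$.

Put $b_p=\varphi(d_p)s$. Then $D_1b_p=0$ and
$$
b_p^*\varphi(a)b_{p'}=s^*\varphi(td_p^*ad_{p'}t)s\approx\sigma(a)_{pp'}\,s^*s .
$$
In the second case
$b_p^*\alpha^k(b_{p'})=s^*td_p^*\alpha^k(d_{p'}t)\alpha^k(s)\approx0$. The entries
of the row $(b_1,\dots,b_R)c$ are therefore the required $y_1,\dots,y_m$.
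\end{proof}

Suppose in addition that $\varphi(A)D\subset D$. The module map
$d\oplus\xi\mapsto d+V(\xi)$ from $D\oplus H$ to $J$ preserves inner products. It
induces a homomorphism $\iota:\K(D\oplus H)\to J$ which extends the inclusion of
$D=\K(D)$ and satisfies
\begin{equation}\label{iota}
\varphi(a)\iota(T)=\iota\big((\varphi\oplus\Theta)(a)T\big).
\end{equation}
We extend $\iota$ unitally to the unitization.

\begin{lem}\label{stable}
Let $B$ be $A$ or $A\otimes C(\T)$, and let $\varphi,\psi:B\to A_\infty$ be
$J$-nuclear unital homomorphisms with $q\circ\varphi=q\circ\psi$. Suppose that
$[\psi(u)\varphi(u)^*]=0$ in $K_1(J)$ when $u$ is one of the $\lambda_i$ or the
generator of $C(\T)$. Then there are an admissible $D$ containing
$(\psi-\varphi)(B)$, a unital weakly nuclear representation $\Theta$ of $B$ on a
countably generated Hilbert $D$-module $H$, and unitaries
$v_m\in1+\K(D\oplus H)$ such that
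$\Ad v_m\circ(\varphi\oplus\Theta)\to\psi\oplus\Theta$ pointwise in norm.
\end{lem}

\begin{proof}
For admissible $D\supset(\psi-\varphi)(B)$, the Cuntz pair $(\varphi,\psi)$ has a
class in $KK_{\rm nuc}(B,D)$. Since $B$ is $KK$-equivalent to a commutative
algebra, this group equals $KK(B,D)$ \cite{Sk}. Since $K_*(B)$ is free, it equals
${\rm Hom}(K_*(B),K_*(D))$ by the universal coefficient theorem. The unitaries
$u$ in the statement generate $K_1(B)$. So by the hypothesis and Lemma \ref{K0},
the induced map $K_*(B)\to K_*(J)$ is zero. As $K_*(B)$ is countable, we can
enlarge $D$ so that the class itself is zero.

Now apply the stable uniqueness theorem \cite[Section 3]{DE}, recalled in
\cite[Section 2]{Sch}. It says that a weakly nuclear Cuntz pair with zero class in
$KK_{\rm nuc}$ becomes approximately unitarily equivalent, by unitaries in
$1+\K$, after a weakly nuclear representation is added to both members. The
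representations it involves need not be unital. But the two sums take the same
value at $1$, and the unitaries asymptotically commute with this projection. We
cut down by it and take polar decompositions.
\end{proof}

\begin{prop}\label{unique}
If $\varphi,\psi:A\to A_\infty$ are as in Lemma \ref{stable}, then
$\psi=\Ad u\circ\varphi$ for a unitary $u\in1+J$.
\end{prop}

\begin{proof}
Apply Theorem \ref{absorb} to $\varphi$ and the $\Theta$ of Lemma \ref{stable}.
Since $(\psi-\varphi)(A)\subset D$ annihilates $V(H)$, formula \eqref{iota} holds
for $\psi$ too. Hence
$$
\iota(v_m)\varphi(a)-\psi(a)\iota(v_m)
=\iota\big(v_m(\varphi\oplus\Theta)(a)-(\psi\oplus\Theta)(a)v_m\big)\to0,
$$
and the diagonal argument gives $u$.
\end{proof}

\section{Stability}

Let $\U$ be the group of unitaries in $1+J$ which commute with $A$.

\begin{theo}\label{stab}
Let $\alpha$ be an aperiodic automorphism of $A$. If $z\in\U$ and $[z]=0$ in
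$K_1(J)$, then $z=v\alpha(v^*)$ for some $v\in\U$.
\end{theo}

As in the proofs that use Rohlin towers, we first need a short homotopy. Below
$\rho_s$ denotes the $2\times2$ rotation matrix with angle $s$.

\begin{lem}\label{chain}
If $z\in\U$ and $[z]=0$, then for any $m\in\N$ there are
$z_0=1,z_1,\dots,z_m=z$ in $\U$ with $\|z_j-z_{j-1}\|\le7/m$.
\end{lem}

\begin{proof}
Apply Lemma \ref{stable} to the homomorphisms $\id\times z$ and $\id\times1$ of
$A\otimes C(\T)$. Write the resulting representation as $\Theta\times Z$, where
$\Theta$ is its restriction to $A$. We obtain unitaries $v\in1+\K(D\oplus H)$ which
commute as nearly as we please with $\id\oplus\Theta$ on a given finite set, and
which satisfy
$$
z\oplus1\approx v^*(1\oplus Z)v(1\oplus Z)^*.
$$
On $D\oplus H\oplus H$ put
$$
Z_s=1\oplus\rho_s(Z\oplus1)\rho_s^*,\qquad w_s=(v\oplus1)^*Z_s(v\oplus1)Z_s^*
\qquad(0\le s\le\pi/2).
$$
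The unitaries $w_s$ lie in $1+\K(D\oplus H\oplus H)$ and nearly commute with
$\id\oplus\Theta\oplus\Theta$, uniformly in $s$. The path has length at most
$2\pi$, starts near $z\oplus1\oplus1$, and ends at $1$. Let $\iota$ be given by
Theorem \ref{absorb} for $\Theta\oplus\Theta$. By \eqref{iota}, equally spaced
points on the path $\iota(w_s)$ solve the problem approximately. The diagonal
argument concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $z_0,\dots,z_m$ as in Lemma \ref{chain}. Let $x\in J\cap A'$ be a positive
contraction with $\alpha(x)=x$ which is a unit for all $z_j-1$. Let $D$ be an
$\alpha$-invariant subalgebra, admissible for the inclusion of $A$, which contains
$x$ and all $z_j-1$. Let $V:D^m\to J$ be given by the second case of Theorem
\ref{absorb}, with $A$ acting on $D^m$ by left multiplication.

Put $\HH=\C\oplus(\C^m\otimes\ell^2(\Z))$, and let $W=1\oplus(1\otimes W_0)$, where
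$W_0$ is the bilateral shift. Map $D\otimes\HH=D\oplus(D^m\otimes\ell^2(\Z))$ into
$J$ by the inclusion on the first summand and by
$\xi\otimes\delta_k\mapsto\alpha^k(V(\alpha^{-k}(\xi)))$ on the second. This map
preserves inner products, commutes with left multiplication by $A$, and carries
$\alpha\otimes W$ to $\alpha$. So it induces a homomorphism
$\iota:D\otimes\K(\HH)\to J$ with
$$
a\iota(T)=\iota((a\otimes1)T),\qquad\alpha\circ\iota=\iota\circ\tilde\alpha,
\qquad\text{where }\tilde\alpha=\alpha\otimes\Ad W.
$$
Put $C=D\cap A'$. Then $\iota(z\oplus1)=z$, and $\iota$ maps the unitaries of
$1+C\otimes\K(\HH)$ into $\U$. By the diagonal argument it is enough to find such
a unitary $v$ with $\|v(z\oplus1)\tilde\alpha(v)^*-1\|<8/m$.

We work in the multiplier algebra of $C\otimes\K(\HH)$. Put
$$
Z=\diag(z_0,\dots,z_{m-1}),\qquad c=z\oplus(Z\otimes1),\qquad c'=1\oplus(Z\otimes1).
$$
Define unitaries $Y_k$, $k\in\Z$, by $Y_0=1$ and $Y_k=Z\alpha(Y_{k-1})$. Then
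$Y=1\oplus\bigoplus_kY_k$ satisfies
\begin{equation}\label{fell}
Y\tilde\alpha(Y)^*=c',\qquad Y(z\oplus1)\tilde\alpha(Y)^*=c.
\end{equation}

A cyclic permutation matrix $P=e^{ih}$ on $\C\oplus\C^m$ conjugates $z\oplus Z$ to
$\diag(z_0,z_1,\dots,z_m)$. This is within $7/m$ of
$1\oplus Z=\diag(z_0,z_0,\dots,z_{m-1})$. Choose a unit vector $\eta\in\ell^2(\Z)$
with $\|W_0\eta-\eta\|$ very small. Let $h$ act on the subspace
$\C\oplus(\C^m\otimes\eta)$ of $\HH$, and as zero on its complement. Put
$v_0=\exp(ix\otimes h)\in1+C\otimes\K(\HH)$.

Since $\alpha(x)=x$ and $WhW^*\approx h$, we have
$\tilde\alpha(v_0)\approx v_0$. The subspace above reduces $c$ and $c'$, and on its
complement $c=c'$ and $v_0=1$. On the subspace itself
$v_0cv_0^*=P(z\oplus Z)P^*$, because $x$ is a unit for all $z_j-1$. Therefore
$\|v_0c\tilde\alpha(v_0)^*-c'\|<8/m$. The unitary $v=Y^*v_0Y$ lies in
$1+C\otimes\K(\HH)$, and by \eqref{fell}
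$$
v(z\oplus1)\tilde\alpha(v)^*-1=Y^*\big(v_0c\tilde\alpha(v_0)^*-c'\big)\tilde\alpha(Y).
\qedhere
$$
\end{proof}

To meet the hypothesis $[z]=0$ we shall correct by the following lemma. Let $\E$
be the set of edges of the Cayley tree of $\Gamma$. The group acts freely on it
from the left, giving a representation $\lambda_\E$ on $\ell^2(\E)$. For $g\ne e$
let $\epsilon(g)$ be the edge at $g$ which points towards $e$. Then $\epsilon$ is a
bijection of $\Gamma\setminus\{e\}$ onto $\E$, and
\begin{equation}\label{tree}
g_i\epsilon(g)=\epsilon(g_ig)\quad(g\ne e,g_i^{-1}),\qquad
g_i\epsilon(g_i^{-1})=\epsilon(g_i).
\end{equation}

\begin{lem}\label{central}
For any unitary $y\in1+J$ there is a $z\in\U$ with $[z]=[y]$ in $K_1(J)$.
\end{lem}

\begin{proof}
Let $D\ni y-1$ be admissible for the inclusion of $A$. The representation
$\Theta=1\otimes(\lambda\oplus\lambda_\E)$ on
$H=D\otimes(\ell^2(\Gamma)\oplus\ell^2(\E))$ is weakly nuclear. Let $\iota$ be as in
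\eqref{iota}. The path $R(s)=\diag(y,1)\rho_s\diag(1,y^*)\rho_s^*$ in $1+M_2(D)$ is
$2$-Lipschitz, with $R(0)=\diag(y,y^*)$ and $R(\pi/2)=1$.

Let $t:\Gamma\setminus\{e\}\to[0,\pi/2]$ be equal to $\pi/2$ off a finite set.
Define $Z_t\in1+\K(H)$ to be $y$ on $D\otimes\delta_e$, and $R(t(g))$ on
$D\otimes{\rm span}(\delta_g,\delta_{\epsilon(g)})$. Given $m$, take
$t(g)=\min\{\pi/2,(|g|-1)/m\}$ on the subgroup generated by the $g_i$ with
$i\le m$, and $t(g)=\pi/2$ elsewhere.

For $i\le m$ we have $\|[Z_t,\Theta(\lambda_i)]\|\le2/m$. Indeed, for
$g\ne e,g_i^{-1}$ this follows from \eqref{tree} and $|t(g_ig)-t(g)|\le1/m$. The
three remaining basis vectors
$\delta_e,\delta_{g_i^{-1}},\delta_{\epsilon(g_i^{-1})}$ are sent to
$\delta_{g_i},\delta_e,\delta_{\epsilon(g_i)}$, and $Z_t$ acts as $y,y,y^*$ on
both triples.

Thus $\iota(1\oplus Z_t)$ commutes with $\lambda_i$ up to $2/m$ for $i\le m$. It is
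joined to $y$ by a path of unitaries in $1+J$ of length at most $2\pi$: move $t$
linearly to the constant $\pi/2$, and then rotate $D\otimes\delta_e$ onto the
first summand of $D\oplus H$. By the diagonal argument there is a $z\in\U$ which is
joined to $y$ by seven steps of size at most $1$ through unitaries of $1+J$.
\end{proof}

\section{The invariant}

A unitary $u=e^{ih_1}\cdots e^{ih_l}$ in $M_r(A)$ has the determinant
$\exp(i\sum_j(\Tr\otimes\tau)(h_j))$, which is well defined because
$\tau(K_0(A))=\Z$ \cite{HS}. Let $\Kb(A)$ be the quotient of
$\bigcup_rU(M_r(A))$ by the kernel of the determinant. This abelian group is an
extension of $K_1(A)$ by the group $\T$ of scalars. The classes of the $\lambda_i$
identify it with $\T\times\Z^n$, and the class of a unitary depends continuously
on the unitary. The automorphisms of $\Kb(A)$ fixing $\T$ form the group
$$
G_n=\T^n\rtimes GL_n(\Z).
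$$
For $n=\infty$, $\Z^n$ means the direct sum, $\T^n$ its dual, and $GL_n(\Z)$ its
automorphism group.

A unital endomorphism $\alpha$ of $A$ preserves $\tau$, and so induces a map
$\kappa(\alpha)$ on $\Kb(A)$. We obtain the homomorphism
$$
\inv:\Aut(A)\to\Out(M)\times G_n,\qquad\inv(\alpha)=([\bar\alpha],\kappa(\alpha)).
$$
Approximately unitarily equivalent automorphisms have the same invariant, since
$M$ is full. The next lemma contains the converse.

\begin{lem}\label{aue}
Let $\alpha,\beta$ be unital endomorphisms of $A$ with
$\kappa(\alpha)=\kappa(\beta)$. Suppose that $\alpha=\Ad e^{ih}\circ\beta$ for a
self-adjoint $h\in M$, and let $\tilde h\in A_\infty$ be a self-adjoint lift of
$h$. Then there is a unitary $y\in1+J$ with
$\alpha=\Ad(ye^{i\tilde h})\circ\beta$. If $\alpha$ is an automorphism, we can take
$[y]=0$ in $K_1(J)$.
\end{lem}

\begin{proof}
The maps $\alpha$ and $\varphi=\Ad e^{i\tilde h}\circ\beta$ are $J$-nuclear by
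Lemma \ref{nuc}, and they agree modulo $J$. Fix a generator $\lambda_j$ and put
$b=\beta(\lambda_j)$. Since $\kappa(\alpha)=\kappa(\beta)$, we can write
$\alpha(\lambda_j)b^*\oplus1=e^{ik_1}\cdots e^{ik_l}$ in some $M_r(A)$, with
$\sum_p(\Tr\otimes\tau)(k_p)\in2\pi\Z$. Adding a factor equal to $1$, we can make
this sum zero. The path
$$
Y_t=e^{itk_1}\cdots e^{itk_l}\,\big(e^{itb\tilde hb^*}e^{-it\tilde h}\oplus1\big)
\qquad(0\le t\le1)
$$
joins $1$ to $\alpha(\lambda_j)\varphi(\lambda_j)^*\oplus1$.

Its image under $q$ is a loop of unitaries in $M_r(M)$. The class of this loop in
$K_1(SM)\cong K_0(M)\cong\R$ is
$$
\frac1{2\pi}\Big(\sum_p(\Tr\otimes\tau)(k_p)+\tau(bhb^*)-\tau(h)\Big)=0.
$$
The connecting map $K_1(SM^\infty)\to K_1(J)$ sends the class of the loop to
$\pm[Y_1]$. Hence $[\alpha(\lambda_j)\varphi(\lambda_j)^*]=0$, and Proposition
\ref{unique} gives $y$. For the last assertion replace $y$ by $zy$, where $z\in\U$
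has class $-[y]$ (Lemma \ref{central}).
\end{proof}

Every unitary of $M$ is an exponential, so the lemma applies to any two
automorphisms with the same invariant.

\begin{prop}\label{onto}
The homomorphism $\inv$ is surjective.
\end{prop}

\begin{proof}
Let $\theta\in\Aut(M)$ and $\kappa\in G_n$. Choose unitaries $b_i\in A$ whose classes
are $\kappa([\lambda_i])$. Write $\theta(\lambda_i)b_i^*=e^{\mathrm ih_i}$ with
$h_i\in M$ self-adjoint. We may assume that $\tau(h_i)=0$, by adding to $h_i$ a
suitable integer multiple of $2\pi$ times a projection commuting with it. Lift
$h_i$ to a self-adjoint $\tilde h_i\in A_\infty$ whose terms have trace zero, and
define a representation $\Phi:\Gamma\to U(A_\infty)$ by
$\Phi(g_i)=e^{\mathrm i\tilde h_i}b_i$. It need not extend to $A$, and we first
correct it inside $J$.

{\em Step 1. There are self-adjoint $a_i\in J$ such that
$\lambda_i\mapsto e^{\mathrm ia_i}\Phi(g_i)$ defines a $J$-nuclear homomorphism
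$\varphi:A\to A_\infty$.}

Let $\ell$ be as in Lemma \ref{nuc}, so that
$\Delta_g=\Phi(g)-\ell(\lambda_g)\in J$. Let $x\in J$ be a positive contraction
which commutes with $\Phi(\Gamma)$ and is a unit for all $\Delta_g$. Let $D$ be
admissible for $\ell$ and contain $x$ and all $\Delta_g$. Then $D$ is stable under
multiplication by $\Phi(\Gamma)$.

Identify $\ell^2(\Gamma)$ with $\C\delta_e\oplus\ell^2(\E)$ by means of $\epsilon$,
and put $\pi_0=1\oplus\lambda_\E$. By \eqref{tree}, $\lambda_i$ is $\pi_0(g_i)$
followed by the transposition of $\delta_e$ and $\delta_{g_i}$. This transposition
is $e^{\mathrm i\pi P_i}$ for a rank one projection $P_i$. So
$\pi_s(g_i)=e^{\mathrm i\pi sP_i}\pi_0(g_i)$ defines a norm continuous path of
representations from $\pi_0$ to $\pi_1=\lambda$.

By Fell's absorption principle, $\Phi\otimes\lambda_\E$ on $D\otimes\ell^2(\E)$ is
unitarily equivalent to $1\otimes\lambda_\E$, so it is a weakly nuclear
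representation of $A$. Apply Theorem \ref{absorb} to it and to $\ell$. As
$\Delta_g$ annihilates the range of $V$, we obtain
$\iota:D\otimes\K(\ell^2\Gamma)\to J$ with
$\Phi(g)\iota(T)=\iota((\Phi\otimes\pi_0)(g)T)$. Put $a_i=\pi\,\iota(x\otimes P_i)$,
and let $\Phi'$ be the representation of $\Gamma$ with
$\Phi'(g_i)=e^{\mathrm ia_i}\Phi(g_i)$. Since $x$ commutes with $\Phi(\Gamma)$,
$$
\Phi'(g)\iota(T)=\iota(\Psi(g)T),\qquad\Psi(g)=(\Phi(g)\otimes1)\pi_x(g),
$$
where $\pi_x(g)$ is the function $s\mapsto\pi_s(g)$ evaluated at $x$.

We claim that $\Phi'$ extends to a weakly nuclear homomorphism $A\to J^{**}$.
Extend $\iota$ normally to $D^{**}\bar\otimes B(\ell^2\Gamma)$. The projection
$\iota(1)$ commutes with $\Phi'(\Gamma)$. On its complement
$\Phi'(g)=\Phi(g)=\ell(\lambda_g)$, and $\ell$ is weakly nuclear. It remains to
treat $\Psi$. Let $p\in D^{**}$ be the spectral projection of $x$ at $1$. On
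$p\otimes1$ we have $\Psi=\Phi p\otimes\lambda$, and Fell's principle applies again.

Finally let $\mathcal N=(1-p)D^{**}(1-p)$. Since $\Delta_g=\Delta_gp$, we have
$\Phi(g)(1-p)=\ell(\lambda_g)(1-p)$. So $\Phi(\cdot)(1-p)$ is a weakly nuclear
homomorphism $A\to\mathcal N$, and it gives a representation of
$A\otimes_{\min}\mathcal N'$ commuting with $x(1-p)$. We therefore have a
representation of
$$
A\otimes_{\min}C[0,1]\otimes_{\min}B(\ell^2\Gamma)\otimes_{\min}\mathcal N'.
$$
Compose it with the homomorphism $\lambda_g\mapsto\lambda_g\otimes\pi_\bullet(g)$ from
$A$ to the first three factors. This shows that the product of $\Psi$ on
$(1-p)\otimes1$ with the commutant $\mathcal N'\otimes1$ of
$\mathcal N\bar\otimes B(\ell^2\Gamma)$ is continuous for the minimal norm. The claim
follows.

Since $q(\Phi'(g))=\theta(\lambda_g)$ and $A_\infty$ embeds in
$J^{**}\oplus M^\infty$, the representation $\Phi'$ extends to the required
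$\varphi$, and $q\circ\varphi=\theta|_A$.

{\em Step 2. There is a unital endomorphism $\psi$ of $A$ with
$\kappa(\psi)=\kappa$ and $\psi=\Ad w\circ\theta|_A$ for a unitary $w\in M$.}

For any two reindexings, $r^*\circ\varphi$ and $r'^*\circ\varphi$ agree modulo $J$.
The unitary $r^*(\varphi(\lambda_i))r'^*(\varphi(\lambda_i))^*$ is joined to $1$ in
$1+J$ by scaling $a_i$ and $\tilde h_i$ to zero. So the two maps are conjugate by a
unitary of $1+J$, by Proposition \ref{unique}.

Represent $\varphi$ by maps $\varphi_k:A\to A$. Arguing by contradiction, we see that
for each finite $F\subset A$ and $\eps>0$, and for all sufficiently large $k$ and
$l$, there is a unitary $u\in A$ with $\|u-1\|_2<\eps$ and
$\|u\varphi_l(a)u^*-\varphi_k(a)\|<\eps$ for $a\in F$. Let $F_m$ be finite sets
increasing to a dense $*$-subring of $A$ over $\mathbb Q+\mathrm i\mathbb Q$ which
contains the $\lambda_i$. Choose $k_1<k_2<\cdots$ and unitaries $u_m$ which
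compare $\varphi_{k_{m+1}}$ with $\varphi_{k_m}$ in this way, for $F_m$ and $2^{-m}$.
Then $\Ad(u_1\cdots u_{m-1})\circ\varphi_{k_m}$ converges on that subring and defines
a unital endomorphism $\psi$. The products $u_1\cdots u_m$ converge in $\|\cdot\|_2$
to a unitary $w$, and $\psi=\Ad w\circ\theta|_A$. The terms of
$e^{\mathrm ia_i}e^{\mathrm i\tilde h_i}$ have determinants tending to $1$. So
$\psi(\lambda_i)$ and $b_i$ have the same class in $\Kb(A)$.

{\em Step 3.} Construct $\psi'$ in the same way from $\theta^{-1}$ and $\kappa^{-1}$.
By Lemma \ref{aue}, $\psi'\circ\psi$ and $\psi\circ\psi'$ are approximately inner.
Elliott's intertwining \cite[Corollary 2.3.4]{R} gives an automorphism $\sigma$
approximately unitarily equivalent to $\psi$. Then $\kappa(\sigma)=\kappa$, and
$[\bar\sigma]=[\theta]$ because $M$ is full.
\end{proof}

\begin{lem}\label{generic}
Each fibre of $\inv$ contains an aperiodic automorphism.
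\end{lem}

\begin{proof}
By Lemma \ref{aue} and Proposition \ref{onto}, a fibre $X$ is a coset of the group
of approximately inner automorphisms. So it is a non-empty Polish space. Let
$(u_j)$ be dense in $U(A)$. The members of $X$ which are not aperiodic are covered
by the closed sets
$$
X_{k,j}=\{\beta\in X:\|\beta^k-\Ad u_j\|\le1/2\},\qquad k,j\ge1.
$$
By Baire's theorem it suffices to show that these have empty interior.

Suppose that $\beta$ is an interior point of $X_{k,j}$. Let $x=(x_l)\in J\cap A'$ be
a $\beta$-invariant positive contraction which is a unit for an element of $J$ whose
terms all have norm one. Then $\beta_l=\Ad e^{i\pi x_l/k}\circ\beta$ tends to
$\beta$, so $\|\beta_l^k-\beta^k\|\le1$ for large $l$. Since
$\|\beta(x_l)-x_l\|\to0$, it follows that
$\limsup_l\|\Ad e^{i\pi x_l}-\id\|\le1$. But $\|x_l\|\to1$ and $\tau(x_l)\to0$, so the
spectrum of $x_l$ has points near $0$ and near $1$. As $A$ is simple, there are
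$a_l\in A$ of norm one with $\|x_la_l-a_l\|\to0$ and $\|a_lx_l\|\to0$. Then
$\|\Ad e^{i\pi x_l}(a_l)+a_l\|\to0$, a contradiction.
\end{proof}

\section{Outer conjugacy}

\begin{theo}\label{equal}
Let $\alpha$ and $\beta$ be aperiodic automorphisms of $A=C^*_r(\F_n)$, where
$2\le n\le\infty$. The following conditions are equivalent:
\begin{enumerate}
\item $\inv(\alpha)=\inv(\beta)$;
\item $\alpha$ and $\beta$ are approximately unitarily equivalent;
\item $\alpha=\Ad U\circ\sigma\circ\beta\circ\sigma^{-1}$ for a unitary $U\in A$ and
an approximately inner automorphism $\sigma$.
\end{enumerate}
\end{theo}

\begin{proof}
Clearly (3) implies (2), and we have seen that (2) implies (1). Assume (1). By
Lemma \ref{aue} we have $\alpha=\Ad u\circ\beta$, where $u=ye^{i\tilde h}$, $[y]=0$
and $q(\tilde h)\in M$. For two reindexings put
$$
z=r^*(u)\,r'^*(u)^*=r^*(y)\cdot e^{ir^*(\tilde h)}e^{-ir'^*(\tilde h)}\cdot r'^*(y)^*.
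$$
This belongs to $\U$. Each of the three factors has class zero in $K_1(J)$, the
middle one because $r^*(\tilde h)-r'^*(\tilde h)\in J$. The unitary
$z'=r^*(u)^*r'^*(u)$ also belongs to $\U$. It has class zero because it is
conjugate to $z^*$ in $A_\infty$. By Theorem \ref{stab}, $z=v\alpha(v^*)$ and
$z'=v'\beta(v'^*)$ with $v,v'\in\U$.

Represent $u$ by unitaries $u_k\in A$, so that $\Ad u_k\circ\beta\to\alpha$
pointwise. Arguing by contradiction along two increasing sequences of indices, we
obtain the following statement.
\begin{itemize}
\item[$(*)$] For any finite $F\subset A$ and $\eps>0$ there is a $k(F,\eps)$ such
that, whenever $k,l\ge k(F,\eps)$, there are unitaries $v,v'\in A$ commuting with $F$
up to $\eps$ and satisfying
$\|u_ku_l^*-v\alpha(v^*)\|<\eps$ and $\|u_k^*u_l-v'\beta(v'^*)\|<\eps$.
\end{itemize}

Now we intertwine as in \cite{EK}. Let $(x_j)$ be dense in $A$. Put $\gamma_m=\alpha$
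for even $m$ and $\gamma_m=\beta$ for odd $m$. We choose integers $k_1<k_2<\cdots$
and unitaries $v_1,v_2,\dots$, and define
$$
p_0=1,\quad
p_m=\begin{cases}p_{m-1}u_{k_m}&(m\text{ odd}),\\ p_{m-1}u_{k_m}^*&(m\text{ even}),\end{cases}
\qquad s_{-1}=s_0=1,\quad s_m=v_ms_{m-2}.
$$
Suppose that $k_1,\dots,k_{m-1}$ and $v_1,\dots,v_{m-2}$ have been chosen. Let $F_m$
consist of $p_{m-1}$ and the elements $x_j$ and $s_{m-2}x_js_{m-2}^*$ for $j\le m$.
Choose $k_m\ge k(F_m,2^{-m})$ larger than $k_{m-1}$. If $m\ge2$, we can then choose
$v_{m-1}$ by $(*)$, applied to $k_{m-1}$ and $k_m$. In this way, for every $m$, the
unitary $v_m$ commutes with $F_m$ up to $2^{-m}$, and
$$
\|p_{m-1}^*p_{m+1}-v_m\gamma_{m+1}(v_m^*)\|<2^{-m}.
$$

By the choice of $F_m$, the automorphisms $\Ad s_m$ and their inverses converge
pointwise along the even integers and along the odd integers. The limits
$\sigma_0$ and $\sigma_1$ are approximately inner automorphisms. Put
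$c_m=s_{m-1}^*p_m\gamma_m(s_{m-1})$. Then
$$
\|c_{m+1}-c_{m-1}\|=\|v_m^*p_{m+1}\gamma_{m+1}(v_m)-p_{m-1}\|
\le2^{-m}+\|v_m^*p_{m-1}v_m-p_{m-1}\|\le2^{-m+1}.
$$
So $c_m$ converges in norm, to a unitary $c$ along the even integers and to a
unitary $c'$ along the odd integers. We have
$$
\Ad p_m\circ\gamma_m=\Ad s_{m-1}\circ\Ad c_m\circ\gamma_m\circ\Ad s_{m-1}^*.
$$
Moreover $\Ad p_m\circ\gamma_m-\Ad p_{m-1}\circ\gamma_{m-1}\to0$ pointwise, because
$\Ad u_k\circ\beta\to\alpha$. In the limit,
$$
\sigma_1\circ\Ad c\circ\alpha\circ\sigma_1^{-1}=\sigma_0\circ\Ad c'\circ\beta\circ\sigma_0^{-1}.
$$
This is (3), with $\sigma=\sigma_1^{-1}\circ\sigma_0$ and $U=c^*\sigma(c')$.
\end{proof}

\begin{theo}\label{main}
Let $2\le n\le\infty$. Two aperiodic automorphisms $\alpha,\beta$ of $C^*_r(\F_n)$
are outer conjugate if and only if $\bar\alpha$ and $\bar\beta$ are outer conjugate
on $L(\F_n)$ and $\kappa(\alpha)$ and $\kappa(\beta)$ are conjugate in
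$\T^n\rtimes GL_n(\Z)$. The map $\inv$ induces a bijection from the outer conjugacy
classes of aperiodic automorphisms onto the conjugacy classes of
$\Out(L(\F_n))\times(\T^n\rtimes GL_n(\Z))$.
\end{theo}

\begin{proof}
The conditions are necessary because $\inv$ is a homomorphism which is trivial on
inner automorphisms. If they hold, Proposition \ref{onto} gives an automorphism
$\sigma$ with $\inv(\sigma\circ\beta\circ\sigma^{-1})=\inv(\alpha)$, and Theorem
\ref{equal} applies. Surjectivity is Lemma \ref{generic}.
\end{proof}

\begin{cor}
The aperiodic automorphisms of $C^*_r(\F_n)$ which become inner on $L(\F_n)$ are
classified up to outer conjugacy by the conjugacy classes of
$\T^n\rtimes GL_n(\Z)$. The approximately inner aperiodic automorphisms form a single
outer conjugacy class.
\end{cor}

\begin{rem}
Aperiodicity cannot be dropped: by Lemma \ref{generic} the identity has the same
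invariant as some aperiodic automorphism. It is automatic, however, when
$\inv(\alpha)$ has infinite order. This is the case for a gauge automorphism
$\lambda_i\mapsto z_i\lambda_i$ with some $z_i$ not a root of unity, for an
automorphism of $\F_n$ acting with infinite order on $\Z^n$, and for the free shift
on $C^*_r(\F_\infty)$. Every automorphism whose invariant is conjugate to that of
one of these is outer conjugate to it.
\end{rem}

\begin{rem}
In the setting of \cite{EK} the invariant involves no von Neumann algebra, because
Connes' theorem disposes of that part of the problem. For the free group factor
there is no such theorem, and we do not attempt to describe the conjugacy classes of
$\Out(L(\F_n))$. Theorem \ref{main} shows that each of them occurs on
$C^*_r(\F_n)$, and that the only further invariant of an aperiodic automorphism is
the class of $\kappa(\alpha)$.
\end{rem}

\end{document}
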